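# Higher regularity for minimisers of the total harmonic energy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study homeomorphisms $h:\mathbb X\to\mathbb Y$ of planar domains which minimise the total harmonic energy
$$\mathsf E(h)=\frac12\int_{\mathbb X}|Dh|^2+\frac12\int_{\mathbb Y}|Dh^{-1}|^2 .$$
The second term is the mean distortion of $h$. This functional is not conformally invariant, so its inner variational equation gives no holomorphic differential, and its integrand is singular where the Jacobian vanishes. We prove that every local minimiser is a real analytic diffeomorphism. For smooth domains and boundary values, every minimiser is a smooth diffeomorphism up to the boundary. No convexity, smallness or extra integrability is assumed. Minimisers between closed Riemannian surfaces of positive genus are also smooth diffeomorphisms.

## 1 Introduction

Let $\mathbb X,\mathbb Y$ be bounded planar domains. A mapping $h$ belongs to $\mathcal H(\mathbb X,\mathbb Y)$ if

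1. $h$ is a sense-preserving homeomorphism of $\mathbb X$ onto $\mathbb Y$,
2. $h\in W^{1,2}(\mathbb X)$, and
3. $f=h^{-1}\in W^{1,2}(\mathbb Y)$.

Both $h$ and $f$ then preserve null sets and have positive Jacobian almost everywhere. For a $2\times2$ matrix $F$, with Hilbert–Schmidt norm $|F|$, put $e=\frac12|F|^2$, $J=\det F$ and
$$\mathbb K(F)=\begin{cases}e/J,&J>0,\\ 1,&F=0,\\ \infty,&\text{otherwise.}\end{cases}$$
A change of variables identifies the Dirichlet energy of $f$ with the mean distortion of $h$, see [AIMO]. Hence
$$\mathsf E(h)=\mathsf E(f)=\int_{\mathbb X}W(Dh)\,dz,\qquad W=e+\mathbb K. \tag{1.1}$$
Other positive weights on the two terms reduce to this case by dilating $\mathbb Y$.

Iwaniec and Onninen [IO] studied this energy as a model in hyperelasticity. They proved the existence of minimising homeomorphisms and identified them for planar annuli. In geometry processing it is called the symmetric Dirichlet energy [SS].

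Iwaniec, Martin and Onninen [IMO] conjectured that the $L^p$ mean distortion is minimised by smooth diffeomorphisms. We consider the corresponding question for the functional that treats a mapping and its inverse alike.

**Problem.** *Is every minimiser of $\mathsf E$ a smooth diffeomorphism?*

### 1.1 Inner variational equations.

For a conformally invariant energy, inner variations produce a holomorphic Ahlfors–Hopf differential. The known regularity theory rests on this.

Iwaniec, Kovalev and Onninen [IKO] deduce Lipschitz continuity from it. Martin and Yao [MY1] show that a local minimiser of the $p$-conformal energy, with quasisymmetric boundary values, is a diffeomorphism provided $\mathbb K\in L^1\cap L^r_{loc}$ for some $r>1$. They develop the method further in [MY2, MY3]. Guerra and Tione [GT1] treat a class of conformally invariant polyconvex integrands of quadratic growth, whose stationary points are smooth off a discrete set.

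For $\mathsf E$ the inner variational equation is
$$2\,\partial_{\bar z}\Big[\Big(1+\frac1J\Big)h_z\overline{h_{\bar z}}\Big]=\partial_z\mathbb K . \tag{1.2}$$
The differential is no longer holomorphic, and the quantities being differentiated are known only to be integrable.

General theory does not help. Smooth strongly polyconvex integrands of quadratic growth have partially regular minimisers [Ev], and singularities can occur even in the plane [GT2]. For integrands that blow up as $J\to0$, Ball [Ba] lists as open problems whether minimisers satisfy the Euler–Lagrange equation, have Jacobian bounded below, and are smooth. Bauman, Owen and Phillips [BOP] obtained maximum principles and a priori estimates for a neo-Hookean energy, for solutions already assumed to be regular. We know of no published regularity theorem for general minimisers of $\mathsf E$.

Call $h\in\mathcal H(\mathbb X,\mathbb Y)$ a *local minimiser* if each point of $\mathbb X$ has a neighbourhood $U$ such that $\mathsf E(h)\le \mathsf E(g)$ whenever $g\in\mathcal H(\mathbb X,\mathbb Y)$ agrees with $h$ outside a compact subset of $U$. This includes the minimisers of both the Dirichlet and the traction-free problems.

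**Theorem 1.1.** *Every local minimiser of $\mathsf E$ is a real analytic diffeomorphism of $\mathbb X$ onto $\mathbb Y$, and satisfies $\operatorname{div}DW(Dh)=0$.*

**Theorem 1.2.** *Let $\mathbb X,\mathbb Y$ have $C^\infty$ boundaries, and let $h_0:\overline{\mathbb X}\to\overline{\mathbb Y}$ be a sense-preserving $C^\infty$ diffeomorphism. Then $\mathsf E$ attains its minimum among the mappings in $\mathcal H(\mathbb X,\mathbb Y)\cap C(\overline{\mathbb X})$ which equal $h_0$ on $\partial\mathbb X$. Every minimiser is a $C^\infty$ diffeomorphism of $\overline{\mathbb X}$ onto $\overline{\mathbb Y}$.*

The domains may be non-convex and multiply connected. For the Dirichlet energy alone such a statement is false, since harmonic extensions onto non-convex domains can fold.

**Theorem 1.3.** *Let $\mathbb X,\mathbb Y$ be closed oriented surfaces of the same positive genus, with arbitrary smooth Riemannian metrics. Every homotopy class of sense-preserving homeomorphisms contains a minimiser of $\mathsf E$, and every minimiser is a $C^\infty$ diffeomorphism.*

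This is an analogue for $\mathsf E$ of the Jost–Schoen theorem on harmonic diffeomorphisms [JS]. We also obtain a maximum principle.

**Corollary 1.4.** *If $h$ is a local minimiser and $U\Subset\mathbb X$ is open, then the operator norms of $Dh$ and $(Dh)^{-1}$ attain their maxima over $\overline U$ on $\partial U$.*

The proofs start from the observation that the Euler–Lagrange system of $W$ decouples in the principal axes of $Dh$. As a result the functions $\omega\cdot h$, $|\omega|=1$, have negative Hessian determinant on average over $\omega$. Area functionals of graphs have the same property, and $\mathbb K$ is a limit of these. We approximate a given minimiser accordingly, and then apply the resulting estimates to both $h$ and $h^{-1}$.

Estimates from the sign of a Hessian determinant go back to Bernstein, Morrey and Nirenberg [Ni]. We also use Evans's Caccioppoli inequality [Ev], Widman's hole filling [Wi], and Moser iteration with unbounded ellipticity as in [Tr]. We do not prove uniqueness, and we make no claim about solutions of (1.2) that are not minimisers.

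## 2 The equation and its ellipticity properties.

Let $V$ be a smooth function of $(e,J)$, and let $g\in W^{2,2}_{loc}$ solve
$$\operatorname{div}DV(Dg)=\xi .$$
At a given point, rotate source and target so that $Dg=\operatorname{diag}(\sigma_1,\sigma_2)$ with $\sigma_1\ge|\sigma_2|$. Set
$$\alpha=V_e,\qquad V_{kk}=\frac{\partial^2V}{\partial\sigma_k^2},\qquad \eta=J(V_{ee}+V_{JJ})+2eV_{eJ}.$$
Since $DV(F)=V_eF+V_J\operatorname{cof}F$ and $\operatorname{div}\operatorname{cof}Dg=0$, the system reads
$$V_{11}g^1_{11}+\alpha g^1_{22}+\eta g^2_{12}=\xi^1,\qquad \alpha g^2_{11}+V_{22}g^2_{22}+\eta g^1_{12}=\xi^2. \tag{2.1}$$
For the total energy,
$$\alpha=1+\frac1J,\qquad W_{11}=1+\frac{\sigma_2}{\sigma_1^3},\qquad W_{22}=1+\frac{\sigma_1}{\sigma_2^3},\qquad \eta=0 .$$
All our integrands will satisfy
$$\alpha,\ V_{11},\ V_{22}\ge1,\qquad |\eta|\le1. \tag{2.2}$$
Define
$$Q_1=\frac{V_{11}}\alpha(g^1_{11})^2+(g^1_{12})^2,\qquad Q_2=\frac{V_{22}}\alpha(g^2_{22})^2+(g^2_{12})^2,\qquad Q=Q_1+Q_2 .$$
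By (2.1), $-\det D^2g^1=Q_1+\alpha^{-1}g^1_{11}(\eta g^2_{12}-\xi^1)$, and similarly for $g^2$. As $\alpha^{-2}\le V_{kk}/\alpha$,
$$\sum_k\big|Q_k+\det D^2g^k\big|\le\tfrac12|\eta|Q+|\xi|\sqrt Q. \tag{2.3}$$
The quantity $\mathcal D(g)=-\det D^2g^1-\det D^2g^2$ does not depend on the rotations, and (2.3) gives $Q\le4\mathcal D(g)+4|\xi|^2$. Wherever $\alpha$ and $V_{kk}$ are bounded we therefore have, with constants depending on that bound,
$$|D^2g|^2\le C(Q+|\xi|^2)\le L\big(\mathcal D(g)+2|\xi|^2\big). \tag{2.4}$$

If the axes are frozen at a point, then $\sigma_1\ge g^1_1$ everywhere, with equality at that point. Thus $\partial_i\sigma_1=g^1_{1i}$ almost everywhere, and
$$|\nabla\sigma_1|^2\le\alpha Q. \tag{2.5}$$

### 2.1 The approximating integrands.

For $\delta>0$ put
$$A_\delta=\sqrt{J^2+2\delta e+\delta^2}=\sqrt{(\delta+\sigma_1^2)(\delta+\sigma_2^2)},\qquad \mathbb K_\delta=\frac{A_\delta-J}{\delta}.$$
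Here $A_\delta$ is the area element of the graph $z\mapsto(\sqrt\delta z,g(z))$. It is concave in $\delta$, and $A_0=|J|$. It follows that $\mathbb K_\delta$ increases to $\mathbb K$ as $\delta\downarrow0$, at every matrix.

The integrand $\mathbb K_\delta$ is nonnegative and polyconvex, but its second derivatives are unbounded. We correct this gradually, over many scales, so that $\eta$ stays small. For $0<\delta\le\frac12$ let $\nu_\delta$ be the probability measure $\delta^2\,d\varepsilon/\varepsilon$ on $[\delta^2\exp(-\delta^{-2}),\delta^2]$, and define
$$G=\sqrt{J^2+2\delta e+\delta^2+\varepsilon^2e^2},\qquad W_\delta=e+\frac1\delta\int(G-J)\,d\nu_\delta(\varepsilon).$$

**Lemma 2.1.** *The integrand $V=W_\delta$ is smooth, $D^2V$ and $\alpha$ are bounded, and $V-e$ is nonnegative and polyconvex. It satisfies (2.2), and*
$$e+\mathbb K_\delta\le W_\delta\le e+\mathbb K_\delta+\delta e, \tag{2.6}$$
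$$|\eta|\le2\delta,\qquad e\alpha\le2W_\delta,\qquad \sigma_k^2V_{kk}\le6e\alpha. \tag{2.7}$$

**Proof.** The function $G$ is the Euclidean norm of $(J,\sqrt\delta F,\delta,\varepsilon e)$, so it is polyconvex. This also gives $V_{kk}\ge1$. Replacing $\delta$ by $\delta N^2$ makes $G$ a smooth $2$-homogeneous function of $(F,N)\neq0$, so $D^2G$ is bounded. Inequality (2.6) follows from $A_\delta\le G\le A_\delta+\varepsilon e$.

We have $G_e=(\delta+\varepsilon^2e)/G\in(0,2]$, and
$$G^3G_{ee}=\varepsilon^2(J^2+\delta^2)-\delta^2,\qquad G^3G_{eJ}=-J(\delta+\varepsilon^2e),\qquad G^3G_{JJ}=G^2-J^2 .$$
Hence the coefficient $\eta$ of $G$ is $\varepsilon^2J(J^2+\delta^2-e^2)/G^3$. Since $|J|\le e$, its modulus is at most
$$\frac{\varepsilon^2|J|e^2}{(J^2+\varepsilon^2e^2)^{3/2}}+\varepsilon^2 .$$
The integral of the first term against $d\varepsilon/\varepsilon$ over $(0,\infty)$ is at most $1$. So $|\eta|\le\delta^{-1}(\delta^2+\delta^4)\le2\delta$ for $W_\delta$.

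Next, $eG_e\le(G^2-J^2)/G\le2(G-J)$, which gives $e\alpha\le2W_\delta$.

Finally let $\{j,k\}=\{1,2\}$ and $d=\sigma_k^2-\sigma_j^2$. Then
$$G^3(G_{kk}-G_e)=-\delta d(\delta+\sigma_j^2)+\varepsilon^2\big(\delta^2\sigma_k^2+\tfrac14\sigma_j^2d^2\big).$$
Using $|d|\le2e$, $\sigma_k^2\le 2e$ and $\sigma_k^2(\delta+\sigma_j^2)\le G^2$, we get $\sigma_k^2|G_{kk}-G_e|\le4eG_e$. The last inequality in (2.7) follows. $\Box$

### 2.2 A decay estimate.

We treat interior and boundary points together. Let $\Omega$ be a domain, and let $\Gamma$ be a possibly empty smooth open arc of $\partial\Omega$. Mappings are assumed to have smooth boundary values on $\Gamma$.

A *cell* $D_r=\Omega\cap B(z_0,r)$ is either a disc in $\Omega$, or has its centre on $\Gamma$ and is so small that it is close to a half-disc. Put $\Gamma_r=\Gamma\cap B(z_0,r)$. A *cut-off* is a function $\zeta\in C_0^\infty(B(z_0,r))$ with $0\le\zeta\le1$. It need not vanish on $\Gamma_r$.

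In this subsection and in Section 3, constants $C$ depend only on the ellipticity bounds. Constants $C'$ may also depend on the data.

**Lemma 2.2.** *Suppose $w\in W^{1,2}(D_r)\cap W^{2,2}_{loc}(D_r\cup\Gamma_r)$ satisfies $|D^2w|^2\le L(\mathcal D(w)+2|\xi|^2)$. There is $\beta=\beta(L)>0$ such that, for every matrix $F$ and $0<\theta\le\frac12$,*
$$\int_{D_{\theta r}}|D^2w|^2\le \frac{C\theta^\beta}{r^2}\int_{D_r}|Dw-F|^2+\int_{D_r}\big(C|\xi|^2+C'(1+|Dw|^2)\big).$$
*If $Dw$ and $\xi$ are bounded, then $Dw$ is locally Hölder continuous in $D_r\cup\Gamma_r$.*

**Proof.** Let $v$ be a component of $w$. In a boundary cell, choose a smooth field of rotations $R(z)$ such that the second component of $P=R\nabla v$ is the tangential derivative on $\Gamma_r$. Then $P_2=\psi$ on $\Gamma_r$, where $\psi$ is a smooth function determined by the data. In a disc take $R=I$ and $\psi=0$. For every constant $c$,
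$$\int\zeta^2\,dP_1\wedge d(P_2-\psi)=-\int(P_1-c)\,d\zeta^2\wedge d(P_2-\psi).$$
Also $\det DP=\det D^2v+O(|\nabla v||D^2v|+|\nabla v|^2)$. Write $b=C|\xi|^2+C'(1+|Dw|^2)$. Summing over the two components and using Young's inequality gives
$$\int\zeta^2|D^2w|^2\le C\sum\int|\nabla\zeta|^2|P_1-c|^2+\int_{\operatorname{spt}\zeta}b .$$

Let $I(\rho)=\int_{D_\rho}|D^2w|^2$. Choosing the constants $c$ from the entries of $FR(z_0)^T$ bounds $I(r/2)$ by $Cr^{-2}\int_{D_r}|Dw-F|^2+C\int_{D_r}b$.

Now take a cut-off for $D_\rho\subset D_{2\rho}$, and let $c$ be the mean of $P_1$ over $D_{2\rho}\setminus D_\rho$. Poincaré's inequality gives $I(\rho)\le C(I(2\rho)-I(\rho))+C\int_{D_{2\rho}}b$. Filling the hole,
$$I(\rho)\le\frac C{C+1}I(2\rho)+\int_{D_{2\rho}}b .$$
Iteration proves the estimate. If $b$ is bounded, it shows that $I(\rho)$ decays like a positive power of $\rho$, locally uniformly in the centre. Morrey's lemma then gives Hölder continuity. $\Box$

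## 3 Regularity for the approximating problems.

The integrands $W_\delta$ are not convex, so an estimate for regular solutions does not apply directly to their minimisers. We obtain regularity by deforming the integrand in steps of fixed length.

Call $g\in W^{1,2}(\Omega)$ an *almost minimiser* for $V$ if there is $\gamma\in(0,1]$ such that
$$\int_{D_r}V(Dg)\le\int_{D_r}V(Dg+D\phi)+C'r^\gamma\int_{D_r}(1+|Dg|^2) \tag{3.1}$$
for all small cells and all $\phi\in W^{1,2}_0(D_r)$, locally uniformly in $\Omega\cup\Gamma$.

Call $g$ a *penalised minimiser* if it minimises $\int_\Omega V(Dg)+\mu|g-g_0|^2$ over $g_0+W_0^{1,2}(\Omega)$, for some $\mu\ge0$ and $g_0\in W^{1,2}(\Omega)$. It then solves $\operatorname{div}DV(Dg)=\xi$ with $\xi=2\mu(g-g_0)\in L^4$.

If $e\le V\le C(1+e)$, a penalised minimiser satisfies (3.1) with $\gamma=\frac12$. Indeed, we need only consider those $\phi$ which lower $\int_{D_r}V$. For these $\int|D\phi|^2\le C\int_{D_r}(1+|Dg|^2)$. The penalty increases by at most $\int|\xi||\phi|+\mu|\phi|^2$, and the Hölder and Poincaré inequalities give the claim.

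**Proposition 3.1.** *Let $V(e,J)$ be smooth and satisfy (2.2). Suppose that $D^2V$ and $\alpha$ are bounded, and that $V-e$ is nonnegative and quasiconvex. Then:*

*(a) the gradient of every almost minimiser is locally Hölder continuous in $\Omega\cup\Gamma$;*

*(b) every penalised minimiser lies in $W^{2,2}_{loc}(\Omega\cup\Gamma)$.*

**Proof.** The system satisfies the Legendre–Hadamard condition, so (a) implies (b) by difference quotients. The integrands $V_t=e+t(V-e)$, $0\le t\le1$, satisfy the hypotheses uniformly, and (b) holds for $V_0=e$. It is therefore enough to find $t_0>0$ such that (b) for $V_t$ implies (a) for $V_s$ whenever $|s-t|\le t_0$.

Let $g$ be an almost minimiser for $V_s$, and let $F$ be the mean of $Dg$ over a small cell $D_r$. Put
$$\Phi(r)=r^{-2}\int_{D_r}|Dg-F|^2,\qquad \Upsilon(r)=C'r^{\gamma-2}\int_{D_r}(1+|Dg|^2).$$
The functions $\hat V_t(X)=V_t(F+X)-V_t(F)-DV_t(F)X$ satisfy, uniformly in $F$,
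$$\begin{gathered}\int\hat V_t(D\phi)\ge\frac12\int|D\phi|^2\qquad(\phi\in W_0^{1,2}),\\ |\hat V_t(X)-\hat V_t(Y)|\le C(|X|+|Y|)|X-Y|,\qquad |\hat V_t(X)-\hat V_s(X)|\le C|t-s||X|^2.\end{gathered} \tag{3.2}$$

*Step 1: a comparison mapping.* Let $w$ minimise $\int_{D_r}V_t(Dw)+r^{-2}|w-g|^2$ over $g+W_0^{1,2}(D_r)$. Then
$$r^{-2}\int|w-g|^2\le\int\hat V_t(Dg-F)-\hat V_t(Dw-F).$$
In particular $\int\hat V_t(Dw-F)\le Cr^2\Phi(r)$. Applying (3.2) with $\phi=w-g$ gives $\int|Dw-F|^2\le Cr^2\Phi(r)$. We may now replace $\hat V_t$ by $\hat V_s$ in the last display, at a cost $C|t-s|r^2\Phi(r)$, and use (3.1). This yields
$$r^{-4}\int_{D_r}|w-g|^2\le C|t-s|\Phi(r)+C\Upsilon(r). \tag{3.3}$$

By (b) for $V_t$, the mapping $w$ is in $W^{2,2}_{loc}(D_r\cup\Gamma_r)$. It satisfies (2.4) with $\xi=2r^{-2}(w-g)$. Let $F_1$ be the mean of $Dw$ over $D_{\theta r}$. Poincaré's inequality, Lemma 2.2 and (3.3) give
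$$(\theta r)^{-2}\int_{D_{\theta r}}|Dw-F_1|^2\le C(\theta^\beta+|t-s|)\Phi(r)+C\Upsilon(r). \tag{3.4}$$

*Step 2: a Caccioppoli inequality.* Let $\theta r/2\le\rho<\rho'\le\theta r$, and take a cut-off $\zeta$ for $D_\rho\subset D_{\rho'}$. Then $\phi=\zeta(g-w)\in W_0^{1,2}(D_{\rho'})$. Put
$$Z=Dg-F_1-D\phi=(1-\zeta)(Dg-F_1)+\zeta(Dw-F_1)-(g-w)\otimes\nabla\zeta .$$
Use (3.2) for $V_s$, expanded about $F_1$, and (3.1) with the competitor $g-\phi$. Integrating over $D_{\rho'}$,
$$\frac12\int|D\phi|^2\le\int\hat V_s(Dg-F_1)+C\int(|D\phi|+|Z|)|Z|\le C\int(|D\phi|+|Z|)|Z|+r^2\Upsilon(r).$$
Hence $\int_{D_{\rho'}}|Dg-F_1|^2\le C\int_{D_{\rho'}}|Z|^2+Cr^2\Upsilon(r)$. Filling the hole and iterating over the radii, as in [Ev], we obtain
$$\int_{D_{\theta r/2}}|Dg-F_1|^2\le C\int_{D_{\theta r}}\Big(|Dw-F_1|^2+\frac{|g-w|^2}{(\theta r)^2}\Big)+Cr^2\Upsilon(r).$$

*Step 3: iteration.* Together with (3.3) and (3.4), this shows
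$$\Phi(\theta r/2)\le C\big(\theta^\beta+\theta^{-4}|t-s|\big)\Phi(r)+C\theta^{-4}\Upsilon(r).$$
Choose $\theta$, and then $t_0$, depending only on $V$, so that
$$\Phi(\theta r/2)\le\tfrac14\Phi(r)+C\Upsilon(r). \tag{3.5}$$

Put $r_j=(\theta/2)^jr$ and $x_j=\Phi(r_j)^{1/2}$. Let $y_j$ be one plus the norm of the mean of $Dg$ over $D_{r_j}$. Then
$$x_{j+1}\le\tfrac12x_j+C'r_j^{\gamma/2}(x_j+y_j),\qquad y_{j+1}\le y_j+C_1x_j .$$
Each step multiplies $y_j+2C_1x_j$ by at most $1+C'r_j^{\gamma/2}$, so this sequence is bounded. It follows that $x_j$ decays geometrically.

For a disc close to $\Gamma$, start the iteration at its distance from $\Gamma$, where the quantities are controlled by a boundary cell. Campanato's theorem now gives (a). $\Box$

## 4 Lipschitz bounds.

Let $h$ be as in Theorem 1.1, with $z_0\in\mathbb X$, or a minimiser as in Theorem 1.2, with $z_0\in\overline{\mathbb X}$. Fix a small cell $D$ centred at $z_0$, and let $\Gamma$ be its boundary arc on $\partial\mathbb X$, if there is one. The inverse $f$ satisfies the same hypotheses at $h(z_0)$.

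We use three known results.

- A non-constant planar mapping $g\in W^{1,2}_{loc}$ with $\mathbb K(Dg)\in L^1_{loc}$ is continuous, open and discrete [IS].
- If such a mapping is a homeomorphism with $\mathbb K(Dg)\in L^1$, then $g^{-1}\in W^{1,2}_{loc}$ and $\frac12\int|Dg^{-1}|^2\le\int\mathbb K(Dg)$ [HK].
- The integral of a nonnegative continuous integrand of quadratic growth, quasiconvex in the gradient, is weakly lower semicontinuous in $W^{1,2}$ [AF].

### 4.1 Approximation of a given minimiser.

We first note that
$$\int_DW(Dh)\le\int_DW(Dg)\qquad\text{for all }g\in h+W_0^{1,2}(D). \tag{4.1}$$
To see this, suppose the right side is finite, and extend $g$ by $h$ outside $D$. In the boundary case extend it further, beyond $\partial\mathbb X$, by a diffeomorphic extension of $h_0$. The resulting map is continuous, open and discrete, and agrees with a homeomorphism outside a compact set. By degree theory it is a homeomorphism with the same image. Its inverse is in $W^{1,2}$, so it is an admissible competitor.

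Let $h_\delta$ minimise
$$\int_DW_\delta(Dg)+|g-h|^2\qquad\text{over }g\in h+W_0^{1,2}(D).$$
By Proposition 3.1, $h_\delta$ is $C^1$ and $W^{2,2}$ locally in $D\cup\Gamma$. It solves (2.1) with $V=W_\delta$ and $\xi=2(h_\delta-h)$.

**Lemma 4.1.** *Along a sequence $\delta\to0$, we have $h_\delta\to h$ in $W^{1,2}(D)$ and $W_\delta(Dh_\delta)\to W(Dh)$ in $L^1(D)$.*

**Proof.** Comparison with $h$ and (2.6) give
$$\limsup_{\delta\to0}\int_DW_\delta(Dh_\delta)+|h_\delta-h|^2\le\int_DW(Dh).$$
Let $g$ be a weak limit. Apply lower semicontinuity to $\mathbb K_{\delta_0}$, and let $\delta_0\to0$. This gives $\int_D\mathbb K(Dg)\le\liminf\int_D\mathbb K_\delta(Dh_\delta)$. Thus $\int_DW(Dg)+|g-h|^2\le\int_DW(Dh)$, and (4.1) forces $g=h$.

The same inequalities show that the Dirichlet integrals converge, so $Dh_\delta\to Dh$ in $L^2$. We may assume convergence almost everywhere. Since $W_\delta\to W$ locally uniformly on $\{J>0\}$, the nonnegative functions $W_\delta(Dh_\delta)$ converge almost everywhere to $W(Dh)$. Their integrals converge too, and so they converge in $L^1$. $\Box$

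### 4.2 The main estimate.

Fix real numbers $n\ge0$ and $M\ge1$. For $g=h_\delta$ write
$$S=\sqrt{1+\sigma_1^2},\qquad \Theta=\min(S,M)^{2n},$$
and abbreviate $W_\delta(Dg)$ to $W_\delta$. By (2.5) and (2.7),
$$S^2|\nabla S|^2\le4W_\delta Q,\qquad S^2\le2(1+W_\delta). \tag{4.2}$$

**Lemma 4.2.** *Let $\zeta$ be a cut-off and $m=1+\sup|\nabla\zeta|$. For $\delta\le\delta(n)$,*
$$\int_D\zeta^2\Theta\,Q\le C(n+1)^5m^2\int_{D\cap\operatorname{spt}\zeta}\Theta\,(1+W_\delta+|\xi|^2), \tag{4.3}$$
*where $C$ is independent of $n$, $M$, $\delta$ and $\zeta$.*

**Proof.** Put
$$\vartheta(\rho)=\min\big(\sqrt{1+\rho^2},M\big)^{2n},\qquad \Xi(\rho)=\rho^{-2}\int_0^\rho\vartheta(r)\,r\,dr .$$
Then $2\Xi+\rho\Xi'=\vartheta$, and both terms on the left are nonnegative. For a smooth scalar function $v$,
$$\vartheta(|\nabla v|)\det D^2v=\operatorname{div}Y,\qquad Y=\Xi(|\nabla v|)\,(\operatorname{cof}D^2v)\nabla v. \tag{4.4}$$
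We multiply by $-\zeta^2$, integrate, put $v=\omega\cdot g$, and average over unit vectors $\omega$. The estimates below extend from smooth $v$ to $v\in W^{2,2}$ by approximation with the boundary values on $\Gamma$ kept fixed.

*The left side.* In the principal axes,
$$\nabla v=(\sigma_1\omega_1,\sigma_2\omega_2),\qquad D^2v=\omega_1D^2g^1+\omega_2D^2g^2 .$$
As $|\nabla v|$ is even in each $\omega_k$, the mixed terms average to zero. With $d\omega$ the normalised arc length,
$$-\int\vartheta(|\nabla v|)\det D^2v\,d\omega=-\sum_kw_k\det D^2g^k,\qquad w_k=\int\vartheta(|\nabla v|)\,\omega_k^2\,d\omega. \tag{4.5}$$
Since $|\omega_1|^{2n}\Theta\le\vartheta(|\nabla v|)\le\Theta$, we have $c(n+1)^{-3/2}\Theta\le w_k\le\Theta$. By (2.3) and (2.7), the expression (4.5) is at least
$$c(n+1)^{-3/2}\Theta Q-\Theta\big(\delta Q+|\xi|\sqrt Q\big). \tag{4.6}$$

*The interior flux.* The mixed terms in $Y$ also cancel, and
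$$\int Y\,d\omega=\Xi_1\sigma_1\,(g^1_{22},-g^1_{12})+\Xi_2\sigma_2\,(-g^2_{12},g^2_{11}),\qquad 0\le\Xi_k\le\Theta .$$
Substitute for $g^1_{22}$ and $g^2_{11}$ from (2.1), and use $\sigma_k^2V_{kk}/\alpha\le6e$. This gives
$$\Big|\int Y\,d\omega\Big|\le C\Theta\sqrt e\,\big(\sqrt Q+|\xi|\big). \tag{4.7}$$

*The boundary flux.* Let $\nu$ and $\tau$ be the normal and tangent to $\Gamma$, let $\kappa$ be its curvature, and let $\partial_s$ denote differentiation along it. Then
$$Y\cdot\nu=\Xi\,\big(v_\nu\,\partial_sv_\tau-v_\tau\,\partial_sv_\nu+\kappa|\nabla v|^2\big).$$
Both $v_\tau$ and $\partial_sv_\tau$ are bounded in terms of the boundary data. To handle the middle term, set
$$N(p,q)=q\int_0^p\Xi\big(\sqrt{r^2+q^2}\big)\,dr .$$
Then $\Xi\,v_\tau\,\partial_sv_\nu=\partial_s[N(v_\nu,v_\tau)]-N_q\,\partial_sv_\tau$, and $|N|+|N_q|\le C\Theta S$.

Integrate by parts along $\Gamma$. Then use the trace inequality $\int_\Gamma|\psi|\le C\int_D|\nabla\psi|$ for $\psi=\zeta\Theta S^2$, together with (4.2). We find
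$$\Big|\int_\Gamma\zeta^2\,Y\cdot\nu\Big|\le Cm\int_\Gamma\zeta\Theta S^2\le Cm^2\int_{D\cap\operatorname{spt}\zeta}\Theta S^2+C(n+1)m\int_D\zeta\Theta\sqrt{W_\delta Q}. \tag{4.8}$$

For $\delta\le\delta(n)$, the term $\delta\Theta Q$ in (4.6) is absorbed by the first term. Combining (4.6)–(4.8) with Young's inequality gives (4.3). $\Box$

### 4.3 Passage to the limit.

The constant in (4.8) does not depend on the sign of the curvature. The price is the factor $W_\delta$, which is only known to be integrable. We improve its integrability in the limit by using the inverse mapping.

**Proposition 4.3.** *The differential $Dh$ is essentially bounded near $z_0$.*

**Proof.** Now let $\sigma_1,\sigma_2,S$ refer to $h$, and define
$$u=S\min(S,M)^n,\qquad \Lambda=\frac{1+W(Dh)}{S^2}.$$
Let $u_\delta,\Lambda_\delta$ be the corresponding functions for $h_\delta$ and $W_\delta$. By (4.2),
$$|\nabla u_\delta|^2\le4(n+1)^2\Lambda_\delta\Theta Q .$$
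So (4.3) bounds $\zeta\Lambda_\delta^{-1/2}\nabla u_\delta$ in $L^2$, and we may assume it converges weakly.

By Lemma 4.1, $u_\delta\to u$ and $\Lambda_\delta^{1/2}\to\Lambda^{1/2}$ in $L^2$. Hence $\zeta\nabla u_\delta$ converges weakly in $L^1$, and $u\in W^{1,1}_{loc}(D\cup\Gamma)$. The right side of (4.3) converges, and $\xi\to0$ in $L^2$. We obtain
$$\int_D\zeta^2\Lambda^{-1}|\nabla u|^2\le C(n+1)^7m^2\int_{D\cap\operatorname{spt}\zeta}\Lambda u^2. \tag{4.9}$$

First take $n=0$, so that $u=S$. Since $\Lambda S^2=1+W(Dh)$ is integrable, (4.9) and the Cauchy–Schwarz inequality show that $\zeta\nabla S^2\in L^1$. By Sobolev's inequality, $S\in L^4$ near $z_0$.

The same conclusion holds for $f$ near $h(z_0)$. After a change of variables it says that $\sigma_2^{-4}J=\sigma_1\sigma_2^{-3}$ is integrable near $z_0$. As $\mathbb K\le\sigma_1/\sigma_2$,
$$\Lambda^3\le C\Big(1+\frac{\sigma_1^3}{\sigma_2^3(1+\sigma_1^2)^3}\Big)\le C\Big(1+\frac{\sigma_1}{\sigma_2^3}\Big).$$
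Thus $\Lambda\in L^3$ and $S\in L^4$ on some smaller cell $D_{r}$.

Let $r/2\le\rho<\rho'\le r$. Hölder's inequality gives
$$\|\zeta\nabla u\|_{3/2}\le\|\Lambda\|_3^{1/2}\|\zeta\Lambda^{-1/2}\nabla u\|_2,\qquad \int\Lambda u^2\le\|\Lambda\|_2\|u\|_4^2 .$$
With (4.9) and the embedding $W^{1,3/2}\subset L^6$, we get
$$\|u\|_{L^6(D_\rho)}\le\frac{C(n+1)^4}{\rho'-\rho}\,\|u\|_{L^4(D_{\rho'})} .$$
Let $M\to\infty$ and write $k=n+1$. Then
$$\|S\|_{L^{6k}(D_\rho)}\le\Big(\frac{Ck^4}{\rho'-\rho}\Big)^{1/k}\|S\|_{L^{4k}(D_{\rho'})} .$$
Iterate with $k=(3/2)^j$ and radii $\frac r2(1+2^{-j})$. The product of the constants converges, so $S\in L^\infty(D_{r/2})$. $\Box$

## 5 Diffeomorphisms; proofs of Theorems 1.1 and 1.2.

**Existence in Theorem 1.2.** A minimising sequence has a weak limit with trace $h_0$. Since $W=\sup_\delta(e+\mathbb K_\delta)$, the limit has energy at most the infimum. The argument for (4.1) shows that it is an admissible homeomorphism.

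**Regularity.** Apply Proposition 4.3 to both $h$ and $f$. On a small cell about $z_0$, the differential $Dh$ then takes its values in a compact subset $\mathcal K$ of $\{J>0\}$.

Choose a smooth matrix-valued function $\chi$, compactly supported in $\{J>0\}$, with $\chi(F)=F$ on $\mathcal K$. By (2.6) and (2.7), the coefficients $\alpha$ and $V_{kk}$ of $W_\delta$ are bounded on $\operatorname{spt}\chi$, uniformly in $\delta$. The first inequality in (2.4), together with (4.3) for $n=0$, shows that $\chi(Dh_\delta)$ is bounded in $W^{1,2}$ near $z_0$. Its limit is $\chi(Dh)=Dh$. So $h\in W^{2,2}$ near $z_0$.

The integrand $W$ is smooth near $\mathcal K$. We may therefore differentiate (4.1) along $h+t\phi$, for smooth $\phi$ compactly supported in this cell, and obtain $\operatorname{div}DW(Dh)=0$. Hence (2.4) holds for $h$ with $\xi=0$. By Lemma 2.2, $Dh$ is Hölder continuous near $z_0$, up to the boundary.

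The system satisfies the Legendre–Hadamard condition and has analytic coefficients. Its $C^{1,\beta}$ solutions are real analytic in the interior, and are smooth up to a smooth boundary carrying smooth Dirichlet data [Mo, Chapter 6]. Finally $J>0$ at $z_0$, because $Dh$ takes values in $\mathcal K$. As $h$ is a homeomorphism and $z_0$ was arbitrary, both theorems follow. $\Box$

**Proof of Corollary 1.4.** Let $\ell>\max_{\partial U}\sigma_1$. Use (4.4) and (4.5) for $g=h$, with a continuous weight $\vartheta\ge0$ that vanishes exactly on $[0,\ell]$. The field $Y$ vanishes near $\partial U$, and $\eta=\xi=0$. Therefore $\int_U(w_1Q_1+w_2Q_2)=0$.

Both weights $w_k$ are positive where $\sigma_1>\ell$. By (2.5), $(\sigma_1-\ell)_+$ has zero gradient in $U$, and so it vanishes. The same argument applies to $f$. $\Box$

## 6 Closed surfaces; proof of Theorem 1.3.

Take a minimising sequence in the given homotopy class. By the Courant–Lebesgue lemma, each point is surrounded by a small circle whose image is uniformly short. Since the genus is positive, the enclosed disc maps to the small side of this image. Thus the mappings are equicontinuous, and so are their inverses. A subsequence converges to a homeomorphism in the same class. It is a minimiser by lower semicontinuity of the two Dirichlet integrals.

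Now let $h$ be any minimiser. Choose isothermal coordinates near $z_0$ and $h(z_0)$, with metrics $\lambda(z)^2|dz|^2$ and $\varrho(y)^2|dy|^2$. Extend $\varrho$ to a smooth positive function on the plane, constant near infinity. On a small disc $D$ define $h_\delta$ as in Section 4.1, now with the integrand
$$\lambda(z)^2\,W_\delta\Big(\frac{\varrho(g)}{\lambda(z)}Dg\Big)+|g-h|^2 .$$
Competitors changed only in $D$ stay in the homotopy class. The proofs of (4.1) and Lemma 4.1 apply as before. Two further points need checking.

**Regularity of $g=h_\delta$.** On a small disc $D_r$ with centre $z_1$, let $w$ have the boundary values of $g$ and minimise the unpenalised functional with $\lambda$ and $\varrho$ frozen at $z_1$ and $g(z_1)$.

On every subdisc, the Dirichlet integrals of $g$ and $w$ are bounded by a constant times that of the harmonic replacement plus the area. Morrey's Dirichlet growth theorem [Mo] therefore applies to both. For some $\gamma>0$, the mapping $g$ is locally $\gamma$-Hölder continuous, and
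$$\int_{D_r}(1+|Dg|^2+|Dw|^2)\le C'r^{2\gamma}.$$

Let $z\in D_r$ and $d=\operatorname{dist}(z,\partial D_r)$. By the same theorem, $w(z)$ and $g(z)$ are within $C'r^\gamma$ of their respective means over $B(z,d)$. The mean of $w-g$ there is also at most $C'r^\gamma$ in modulus. This follows from Poincaré's inequality, since $w-g$, extended by zero, vanishes on a fixed fraction of $B(z,2d)$. Thus $|w-g(z_1)|\le C'r^\gamma$ on $D_r$.

Freezing the coefficients in the comparison of $g$ with $w$ now gives (3.1) for the frozen integrand. That integrand is $W_\delta$ up to constant rescalings in a fixed compact range. So (3.5) holds, taking $s=t=1$. As in Section 3, $g$ is locally $C^{1,\beta}$ and hence $W^{2,2}$.

**The main estimate.** Take all norms, singular values and derivatives with respect to the metrics. Then (2.1) holds for the covariant Hessian, with $|\xi|\le C|g-h|$.

The averaged field $\int Y\,d\omega$ is defined intrinsically. Its divergence is computed as in (4.4), except that the third derivatives in $\operatorname{div}\operatorname{cof}D^2v$ no longer cancel. By the Ricci identity they leave a term of size $C(|Dg|+|Dg|^3)$. The only change in (4.3) is therefore an extra term
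$$C(n+1)^5\int\zeta^2\Theta S^4 \tag{6.1}$$
on the right.

By (4.2) and Sobolev's inequality, for $\ell\ge0$,
$$\|\zeta(S^2-\ell)_+\|_2\le C\Big(\int_{\{S^2>\ell\}}W_\delta\Big)^{1/2}\Big(\int\zeta^2Q\Big)^{1/2}+Cm\int(S^2-\ell)_+ . \tag{6.2}$$
Choose $D$ so that the energy of $h$ in $D$ is small. Then (6.2) with $\ell=0$ absorbs (6.1) when $n=0$, and $\int\zeta^2Q$ is bounded uniformly in $\delta$.

Letting $\ell\to\infty$ in (6.2), and using Lemma 4.1, shows that the functions $\zeta^2S^4$ are equi-integrable. So (6.1) passes to the limit, and $S\in L^4_{loc}$ for $h$. Inequality (4.9) acquires the extra term
$$C(n+1)^7\int\zeta^2S^2u^2\le C(n+1)^7\|S\|_4^2\,\|u\|_4^2 ,$$
with norms taken over $\operatorname{spt}\zeta$. The iteration in Proposition 4.3 is unchanged.

Thus $Dh$ and $Df$ are locally bounded, and $h\in W^{2,2}_{loc}$ as in Section 5. The covariant Hessian differs from a positive multiple of the coordinate Hessian by bounded terms. Hence Lemma 2.2 applies with a bounded $\xi$. Schauder theory shows that $h$ is smooth, and its Jacobian is positive. $\Box$
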